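\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{question}{Question}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
\allowdisplaybreaks
\begin{document}

\title{\bf\Large Clique subdivisions in graphs of girth five}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A subdivision of a graph is obtained by replacing its edges with internally disjoint paths. K\"uhn and Osthus (JCT-B, 2002) showed that, for large $d$, minimum degree $d$ and girth at least $15$ force a subdivision of $K_{d+1}$. We prove that, for large $d$, girth at least $5$ is enough. Both the girth and the order of the clique are best possible. This answers a question of Mader from 1999 for all sufficiently large $d$.
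\end{abstract}

\section{Introduction}
A classical problem in extremal graph theory asks which degree conditions force a subdivision of a complete graph. Bollob\'as and Thomason \cite{BT} and Koml\'os and Szemer\'edi \cite{KS} proved that average degree $d$ forces a subdivision of a clique of order $\Omega(\sqrt d)$, and $K_{d,d}$ shows that this is the right order. Much more is true when short cycles are forbidden.

\begin{theorem}[Mader \cite{M98}]
For every $d$ there is a $g$ such that every graph of minimum degree at least $d$ and girth at least $g$ contains a subdivision of $K_{d+1}$.
\end{theorem}

Mader's bound on $g$ is linear in $d$. He then asked whether it suffices to forbid triangles and $4$-cycles.

\begin{question}[Mader \cite{M99}]\label{q}
Does every graph of minimum degree at least $d$ and girth at least $5$ contain a subdivision of $K_{d+1}$?
\end{question}

K\"uhn and Osthus showed that a constant girth suffices.

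\begin{theorem}[K\"uhn and Osthus \cite{KO02,KO06}]
Every graph of minimum degree at least $d$ and girth at least $27$ contains a subdivision of $K_{d+1}$. For large $d$, girth at least $15$ is enough.
\end{theorem}

For girth $5$, the order of the clique was known up to a constant factor.

\begin{theorem}[Liu and Montgomery \cite{LM}]
There is a $c>0$ such that every $C_4$-free graph of average degree $d$ contains a subdivision of a clique of order at least $cd$.
\end{theorem}

Induced versions, with a much larger girth, were recently obtained in \cite{GH,KW}. We answer Question \ref{q} for all large $d$.

\begin{theorem}\label{main}
There is a $d_0$ such that, for every $d\ge d_0$, every graph of minimum degree at least $d$ and girth at least $5$ contains a subdivision of $K_{d+1}$.
\end{theorem}

The clique cannot be enlarged, since the graph may be $d$-regular, and $K_{d,d}$ shows that girth $4$ is not enough. The proof gives no explicit $d_0$, and we do not settle the question for $d<d_0$.

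A graph as in Theorem \ref{main} may have only $O(d^2)$ vertices, so the subdivision may occupy a constant proportion of it. We take the branch vertices from two stars, which ensures that no other vertex is adjacent to three of them. It remains to join about $d^2/2$ pairs of their neighbours. If the graph has a suitable part on $O(d^2)$ vertices, we solve a fractional routing problem there and round the solution. Otherwise we lead all these neighbours into a large expander. In both cases the last paths are chosen at random, and the absence of $4$-cycles bounds the probability that two of them meet. Collision estimates from girth conditions were used for random embeddings of trees by Sudakov and Vondr\'ak \cite{SV} and by Lu and Chen \cite{LC}.

\section{Preliminaries}
Throughout, we suppose that Theorem \ref{main} is false and let $G$ run through a sequence of finite counterexamples with $d\to\infty$. We pass to subsequences freely. Constants do not depend on $d$, and $a\ll b$ means that $a$ is a sufficiently small positive constant in terms of $b$.

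The \emph{mass} of a vertex set $A$ is $m(A)=|A|/d^2$. A set or graph is \emph{bounded} if its mass is $O(1)$. We write $N(A)$ for the set of neighbours of $A$ outside $A$, and $d_A(v)=|N(v)\cap A|$. A \emph{separation} is a vertex partition $(A,Q,A')$ with no edge between $A$ and $A'$. Its \emph{order} is $m(Q)$, and its \emph{closed sides} are $A\cup Q$ and $A'\cup Q$. A vertex $x$ \emph{reaches $H$ through $F$} if some path from $x$ to $H$ has all its vertices other than $x$ in $F$.

We use four known results. The first is a version of Thomas's theorem on lean tree-decompositions. An \emph{adhesion set} is the intersection of two adjacent bags.

\begin{lemma}[Bellenbaum and Diestel \cite{BD}; see {\cite[Section 2]{EW}}]\label{lean}
For every $k$, every graph has a tree-decomposition with adhesion sets of size less than $k$ such that $|Q|\ge\min\{k,|Z\setminus A|,|Z\setminus A'|\}$ for every bag $Z$ and every separation $(A,Q,A')$.
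\end{lemma}

\begin{lemma}[Queyranne \cite{Q}]\label{pendant}
If $f$ is a symmetric submodular function on the subsets of a finite set with at least two elements, then there are distinct elements $a,b$ such that $f(\{a\})\le f(I)$ whenever $a\in I$ and $b\notin I$.
\end{lemma}

\begin{lemma}[Kahn \cite{K}]\label{kahn}
For all $k$ and $\xi>0$ there is a $\zeta>0$ with the following property. If a hypergraph with edges of size at most $k$ has a fractional matching of weight $t$ in which the edges through any two vertices have total weight less than $\zeta$, then it has a matching of size at least $(1-\xi)t$.
\end{lemma}

\begin{lemma}[Chekuri, Vondr\'ak and Zenklusen \cite{CVZ}]\label{cvz}
For every point $\omega$ of the base polytope of a matroid there is a random base $P$ such that $\mathbb P(\sum_{y\in P}a_y\ge2t)\le e^{-t/3}$ whenever $0\le a_y\le1$ and $t\ge\sum_ya_y\omega(y)$.
\end{lemma}

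In a $C_4$-free graph, every vertex set $A$ satisfies
\begin{equation}\label{c4}
\sum_v d_A(v)(d_A(v)-1)\le|A|^2.
\end{equation}
This and the Cauchy--Schwarz inequality give the next lemma.

\begin{lemma}\label{count}
Suppose that, in a $C_4$-free graph, every vertex of $A$ has at least $t\ge2$ neighbours in $Z$. Then $|Z|\ge t^2|A|/(|A|+t)$ and $|A|\le2|Z|^2/t^2$. If $|Z|\le t^2/2$, then $|A|\le2|Z|/t$.
\end{lemma}

\paragraph{Branch vertices.}
Our set $B$ of $d+1$ branch vertices will consist of two vertices $z_1,z_2$ and some of their neighbours. Each $u\in B$ is given a set $N^+(u)$ of $d$ neighbours. The vertices of $T=\bigcup_{u\in B}N^+(u)\setminus B$ are \emph{terminals}. By the girth condition, a terminal has at most one neighbour in each set $\{z_i\}\cup N(z_i)$, so it lies in at most two sets $N^+(u)$. It is \emph{private} if it lies in only one.

Call $u,v\in B$ \emph{joined} if they are adjacent or share a terminal. Each element of $N^+(u)$ which is not a private terminal joins $u$ to a branch vertex, and these branch vertices are distinct by the girth condition. Thus $u$ has at least as many private terminals as there are unjoined pairs containing $u$. To reach a contradiction, it suffices to find disjoint paths in $G-B$, one for each unjoined pair $\{u,v\}$, which run from a private terminal of $u$ to one of $v$ and contain no other terminal.

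\paragraph{Random paths.}
The \emph{load} of a random path is the function $\pi$, where $\pi(v)$ is the probability that $v$ is an interior vertex. The next proof is an extremal length argument, as in He and Schramm \cite{HS}.

\begin{lemma}\label{path}
Let $y,y'$ be distinct vertices of a graph, let $N_y,N_{y'}$ be sets of at least $s$ of their respective neighbours, and let $\beta$ be positive and nondecreasing. Suppose that $|Q|\ge\beta(\min\{|A\cup Q|,|A'\cup Q|\})$ for every separation in which $A$ contains half of $N_y$ and $A'$ contains half of $N_{y'}$. Then some random $y$--$y'$ path has load at most $\frac2s(\one_{N_y}+\one_{N_{y'}})+p$, where $p$ is a convex combination of rearrangements of $(4/\beta(1),4/\beta(2),\dots)$.
\end{lemma}
\begin{proof}
By the minimax theorem, it suffices to find, for each vertex weighting $\ell\ge0$, a path whose interior has weight at most $\ip\ell\pi$ for some $\pi$ of the stated form. Every vertex in the lighter half of $N_y$ has weight at most $2\ell(N_y)/s$, and similarly for $y'$. Reset the weights on these two halves to zero, and let $D$ be the least weight of a path between them.

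For $0\le r<D/2$, let $A_r$ and $A'_r$ consist of the vertices reached from the two halves by paths of weight at most $r$. These sets are disjoint and have no edge between them. List the vertices as $v_1,v_2,\dots$ in the order in which they enter $A_r\cup N(A_r)$, and define $v'_1,v'_2,\dots$ similarly. Applying the hypothesis to the smaller of the two closed neighbourhoods gives
\[
\sum_{v_j\in N(A_r)}\frac1{\beta(j)}+\sum_{v'_j\in N(A'_r)}\frac1{\beta(j)}\ge1.
\]
A vertex $v$ lies in $N(A_r)$ for an interval of length at most $\ell(v)$. Integrating over $r$ gives $D\le\sum_j2(\ell(v_j)+\ell(v'_j))/\beta(j)$, as required.
\end{proof}

Call a random $y$--$y'$ path in $G$ \emph{$C$-spread} if, with $|N_y|,|N_{y'}|\le d$,
\[
\pi\le\frac Cd(\one_{N_y}+\one_{N_{y'}})+p,\qquad 0\le p\le\frac C{d^2},\qquad\sum_v(d^2p(v))^{7/4}\le Cd^2.
\]
Lemma \ref{path} gives an $O(1)$-spread path when $s=\Omega(d)$ and $\beta(j)=\Omega(d^2\max\{1,j/d^2\}^{2/3})$. Since two neighbourhoods share at most one vertex, the loads of two such paths with four distinct ends satisfy
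\begin{equation}\label{collide}
\ip\pi{\pi'}=O(d^{-2}).
\end{equation}
If an end is shared, the bound is $O(1/d)$. By H\"older's inequality,
\begin{equation}\label{holder}
\ip\pi\ell=O(\lambda^{1/7})\quad\text{if }0\le\ell\le\lambda\le1\text{ and }\sum_v\ell(v)^2=O(d^2).
\end{equation}
We use the local lemma in the following form: independent random sets $P_i$ are disjoint with positive probability if $\sum_{j\ne i}\mathbb P(P_i\cap P_j\ne\emptyset)\le1/8$ for every $i$. Our expanders are obtained by the method of Koml\'os and Szemer\'edi \cite{KS}.

\begin{lemma}\label{small}
Let $c\ll\sigma\le1$, and let $R\subseteq V(G)$ be a nonempty set spanning at least $\sigma d|R|$ edges. Then some $H\subseteq R$ with $m(H)\ge c$ has the following property. Let $F\supseteq H$, and let $X$ be a set of at most $cd^2$ vertices outside $F$, divided into pairs. Suppose that, whenever $|Q|<100|X|$, all but at most $|Q|/100$ vertices of $X$ reach $H$ through $F\setminus Q$. Then the pairs can be connected by disjoint paths with interiors in $F$.
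\end{lemma}
\begin{proof}
Put $a=\sigma^2d^2/160$ and $\psi(x)=\max\{x/2,x-a^{1/3}x^{2/3}\}$. Let $H\subseteq R$ be a minimal nonempty set spanning at least $\sigma d\,\psi(|H|)$ edges. Then each $y\in H$ has a set $N_y$ of $s=\lceil\sigma d/2\rceil$ neighbours in $H$. Consider a separation of $G[H]$ with $|A|,|A'|\ge s/2$ and closed sides of sizes $n_1\le n_2$. Lemma \ref{count} gives $n_1\ge8a$, and minimality gives $\psi(|H|)<\psi(n_1)+\psi(n_2)$. Hence
\[
|Q|\ge a^{1/3}\bigl(n_1^{2/3}+n_2^{2/3}-(n_1+n_2)^{2/3}\bigr)\ge a^{1/3}n_1^{2/3}/3.
\]
By Lemma \ref{path}, any two vertices of $H$ are connected by an $O_\sigma(1)$-spread path in $G[H]$.

By Menger's theorem, each $x\in X$ has $100$ paths through $F$ which stop on reaching $H$, and all these paths are disjoint apart from their starts. Choose one for each $x$ at random, and call its end a port. By Chernoff's bound we may assume that $N_y$ contains at most $s/20$ ports for every port $y$. The random path between two paired ports then avoids all other ports with probability at least $1/2$. Condition on this, and apply \eqref{collide} and the local lemma.
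\end{proof}

\begin{lemma}\label{large}
Let $1/M'\ll\lambda\ll1/M\ll c\le1$, with $1/\lambda$ an integer, and put $g(x)=\min\{x,M^{1/3}x^{2/3}\}$. Let $H\subseteq G$ and $W\subseteq V(H)$ satisfy $m(W)\ge M'$ and the following.
\begin{enumerate}
\item[(i)] Every separation of $H$ has order at least $cg(x)$, where $x$ is the mass of its smaller closed side.
\item[(ii)] Every $y\in W$ has at least $d/2$ neighbours of degree at least $d/10$ in $H$.
\item[(iii)] Every vertex $v$ of $H-W$ can be assigned a neighbour $\varphi(v)\in W$, with no vertex used more than three times.
\end{enumerate}
Let $X$, $F$ and $V(H)$ be disjoint, where $X$ consists of at most $2d^2$ vertices divided into pairs. Suppose that a flow sends one unit from each vertex of $X$ through $F$ to $V(H)$, each vertex of $F$ carrying at most $1$ and each vertex of $H$ absorbing at most $\lambda$. Then the pairs can be connected by disjoint paths with interiors in $F\cup V(H)$.
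\end{lemma}
\begin{proof}
Choose $1/M\ll1/\Lambda'\ll1/\Lambda\ll\lambda_1\ll c$. By (ii), Lemma \ref{count} and Lemma \ref{path}, any two vertices of $W$ are connected by an $O_c(1)$-spread path.

We first show that this survives the deletion of a set $Y$ of mass at most $\Lambda$. Let $A_0\subseteq V(H)\setminus Y$ be maximal with $m(A_0)\le M/2$ and $|N_H(A_0)\setminus Y|\le c|A_0|/2$. By (i), $m(A_0)\le2\Lambda/c$. In $H'=H-Y-A_0$, every set $A$ of mass at most $M/4$ has at least $c|A|/2$ neighbours, by maximality. For larger sets the deleted vertices are negligible. Thus $H'$ satisfies (i) with $c/3$. By Lemma \ref{count}, all vertices of $W$ outside some set $\bar Y\supseteq Y\cup A_0$ of mass at most $\Lambda'$ satisfy (ii) in $H'$ with $d/4$ and $d/20$. So there is a $C=C(c)$ such that any two vertices of $W$ are connected by a $C$-spread path, which can be chosen to avoid $Y$ if both ends lie outside $\bar Y$.

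We may take the flow to consist of multiples of $\lambda$. Extend it along the edges $v\varphi(v)$, and let $\omega(y)\le4\lambda$ be the amount ending at $y\in W$. Then $\omega$ has bounded support. For $y$ in this support and $h\in W\setminus\{y\}$, choose $C$-spread $y$--$h$ paths with loads $\pi_{yh}$ so as to minimize $\sum_v(\ell(v)-\lambda_1)_+^2$, where $\ell=\sum_{y,h}\omega(y)\pi_{yh}/|W|$. By \eqref{collide}, $\sum_v\ell(v)^2=O_c(d^2)$, so $Y=\{\ell>\lambda_1\}$ has mass at most $\Lambda$. By minimality, the paths with both ends outside $\bar Y$ avoid $Y$. Their total load is therefore at most $\lambda_1$ everywhere. The other paths have total weight at most $(4\lambda+2/M')\Lambda'd^2$.

Let $p_y=\sum_h(\pi_{yh}+\one_{\{h\}})/|W|$ and $O_y=\{y\}\cup\varphi^{-1}(y)$. By \eqref{collide} and \eqref{holder}, every $y$ in the support satisfies
\[
\sum_{y'}\omega(y')a_{yy'}\le10^{-3},\qquad\text{where }a_{yy'}=\ip{p_y}{p_{y'}}+p_y(O_{y'})=O(1/d).
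\]
The sets of ends of $|X|$ disjoint paths in our extended network are the bases of a matroid (a gammoid). By integrality of flows, $\omega$ lies in its base polytope. Lemma \ref{cvz} gives such paths whose set $P$ of ends satisfies $\sum_{y'\in P}a_{yy'}\le2\cdot10^{-3}$ for all $y\in P$.

For each pair $y,y'\in P$ to be connected, choose $h\in W$ uniformly and take the union of the random paths from $y$ and $y'$ to $h$. Apart from $y$ and $y'$, it avoids $\bigcup_{v\in P}O_v$ with probability at least $0.99$. Condition on this and apply the local lemma.
\end{proof}

\paragraph{Choosing the branch vertices.}
Given $\eps>0$, let $L_0$ be a minimal set with $|L_0|\ge d/10$ and $m(N(L_0))\le2\eps$, and put $G_0=G[L_0\cup N(L_0)]$. A separation of $G$ in which both $A$ and $A'$ contain $d/10$ vertices of $L_0$ has order more than $\eps$. Otherwise, taking $A$ to contain at most half of $N(L_0)$, the set $A\cap L_0$ would contradict minimality.

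Let $L^+=\{v:d_{L_0}(v)\ge d/2\}$, $L=L_0\cap L^+$ and $S_0=V(G_0)\setminus L^+$. By Lemma \ref{count}, $|L_0\setminus L|\le8\eps d$, so $m(V(G_0)\setminus L)\le3\eps$.

We give lists to some vertices of $S_0$ and bar some vertices of $L$. Take each $x\in S_0$ in turn, and let $L_x$ be its current set of unbarred neighbours in $L$. If $|L_x|<\eps^{-1/2}$, bar all of them. Otherwise give $x$ the list $L_x$, charge $1/|L_x|$ to each of its members, and bar those whose total charge has reached $\sqrt\eps$. No charge exceeds $2\sqrt\eps$. Let $D_0$ consist of $V(G_0)\setminus L$ and the barred vertices. Then $m(D_0)\le4\sqrt\eps$. If $u\in V(G_0)\setminus D_0$, then every neighbour of $u$ in $S_0$ has a list containing $u$.

\begin{lemma}\label{escape}
Let $c\ll\eps\ll\tau,\mu,1/q$, with $q$ an integer. Let $z_1,z_2\in V(G_0)\setminus D_0$ be distinct, and let $U$ be a set of $O(d)$ other vertices outside $D_0$, each adjacent to $z_1$ or $z_2$. Fix sets $N^+(u)$ for all these vertices, and a bounded set $Y\subseteq L$. Put each $u\in U$ into a set $C$ independently with probability $b(u)\le1-\mu$, where $(1+\tau)d\le\sum_ub(u)\le2d$.

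With probability at least $0.9$, there are a set $B$ of size $d+1$ with $\{z_1,z_2\}\subseteq B\subseteq C\cup\{z_1,z_2\}$ and a set $E$ of mass at most $1$ such that the following holds. If $m(Q)\le c$ and $H\subseteq Y\setminus(B\cup T)$ has mass at least $\eps$, then all but at most $|Q\cap E|/q+|Q|/(cd)$ terminals reach $H$ through $V(G)\setminus(B\cup T\cup Q)$.
\end{lemma}
\begin{proof}
Say that $u\in C\cup\{z_1,z_2\}$ \emph{occupies} $\{u\}\cup N^+(u)$. Apart from at most four exceptions, a vertex of a list $L_x$ is unoccupied with probability at least $\mu^3$. Each $u\in U$ affects at most two vertices of $L_x$. By Chebyshev's inequality, $L_x$ has fewer than $\mu^3|L_x|/2$ unoccupied vertices with probability $O_\mu(1/|L_x|)$. By the bound on charges, a given $u\in U\cup\{z_1,z_2\}$ has such a neighbour $x$ with probability $O_\mu(\sqrt\eps)$. So with probability at least $0.95$ we can choose $B$ to avoid all such $u$. Each terminal in $S_0$ can then spread weight $q$ evenly over the unoccupied part of its list, and no vertex receives more than $1$. By Hall's theorem these terminals have disjoint sets of $q$ unoccupied neighbours in their lists. Let $E$ be the union of these sets.

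Let $Y'$ consist of $Y$, the possible terminals in $L^+$, and the lists of the possible terminals in $S_0$, with $z_1,z_2$ omitted. Then $|Y'|=O(d^3)$. For $y\in Y'$, fix a set $N_y$ of $\lceil d/2\rceil$ neighbours in $L_0$. For distinct $y,y'\in Y'$, Lemma \ref{path} gives a random path with load at most $\frac4d(\one_{N_y}+\one_{N_{y'}})+4/(\eps d^2)$. For $u\notin\{y,y'\}$, its interior meets $\{u\}\cup N^+(u)$ with probability $O_\eps(1/d)$.

Say that a path \emph{survives} if no such $u$ occupies an interior vertex. Since $1-b\ge e^{-b/\mu}$ and $\sum_ub(u)\le2d$, Jensen's inequality shows that the surviving paths have expected total probability at least $2c_1$, where $c_1=c_1(\eps,\mu)>0$. Each of the $O(d)$ choices defining $C$ changes this total by $O(1/d)$. By McDiarmid's inequality, with high probability it is at least $c_1$ for all $y,y'$.

Given $Q$, call $y$ blocked if $|Q\cap N_y|\ge c_1d/20$. By Lemma \ref{count}, at most $|Q|/(cd)$ vertices are blocked. Any two unblocked vertices of $Y'$ are connected by a surviving path whose interior avoids $Q$, and $H\setminus Q$ contains an unblocked vertex. So a terminal fails to reach $H$ only if it is blocked, or each of its $q$ neighbours in $E$ is blocked or lies in $Q$.
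\end{proof}

\paragraph{Fractional routing.}
Fix $\mu_0=10^{-110}$. In the next two lemmas, $\Gamma$ is a finite graph with positive vertex masses $m(y)$. We write $\int f=\sum_yf(y)m(y)$ and $\ip fg=\int fg$. A \emph{cut} of $\Gamma$ is a pair of sets $A,A'$, possibly overlapping, with no edge between them. We write $Q=V(\Gamma)\setminus(A\cup A')$.

In the application, the vertices of $\Gamma$ are classes of a regular partition, $k_u$ describes the terminals of a branch vertex of class $u$, and $\alpha$ is the proportion of a class covered by one of the two stars.

\begin{lemma}\label{lp}
Let $Z\subseteq V(\Gamma)$ and $\tau>0$. Let $u$ range over a finite probability space with probabilities $p_u$, and let $k_u\ge0$ be supported on $Z$, with $\int k_u=1$ and $\int k_u^2\le1$. Suppose that $\alpha=\frac12\E_uk_u\le1$, and put $\rho(u,v)=1-\frac12\ip{k_u}{k_v}$ and $\bar\rho=\E_{u,v}\rho(u,v)$. Suppose that every cut, possibly after exchanging $A$ and $A'$, satisfies one of the following.
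\begin{enumerate}
\item[(a)] $m(A\cap Z)\le m(Q\setminus Z)+\tau$.
\item[(b)] $m(Q)+\int_{A\cup A'}\alpha^2\ge\frac12+\mu_0$.
\item[(c)] $\alpha\le0.6$, $m(Q)\ge0.4$, and some set $Z'$ has $m(A\cap Z')\le10^{-4}$ and $\int_{Z'}k_u\ge1-10^{-4}$ for all $u$.
\end{enumerate}
Call $(u,y_0,\dots,y_r,v)$ a \emph{route} if $r\ge1$ and $y_0\cdots y_r$ is a walk in $\Gamma$. Then the routes can be given nonnegative weights of total at least $\bar\rho/2-\tau$ such that
\begin{itemize}
\item the routes from $u$ to $v$ have weight at most $p_up_v\rho(u,v)/2$;
\item the uses of $(u,y)$ at either end have weight at most $p_u(1-\alpha(y))k_u(y)m(y)$;
\item the interior visits to $y$ have weight at most $(1-\mu_0)(1-\alpha(y))^2m(y)$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $\rho(v)=\E_u\rho(u,v)$, $c_v=\rho(v)/\bar\rho\ge1/2$, $M_v=(1-\alpha)k_v$ and $\kappa=\min\{0.99,(1-\alpha)^2\}$. Note that $\int M_v=\rho(v)$. We first split $M_v=s_v+\E_ut_{uv}$ into nonnegative functions with
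\begin{equation}\label{split}
\int s_v=\frac{\rho(v)}2,\quad s_v\le c_v\kappa,\qquad\int t_{uv}=\frac{\rho(u,v)}2,\quad t_{uv}\le c_uM_v.
\end{equation}

\step{Two inequalities.} Fix $v$. Let $I=\{y:\kappa<(1-\alpha)^2,\ k_v\ge0.49\}$, $e=\int_Ik_v^2$ and $a=\|2\alpha\|\le1$. On $I$ we have $2\alpha\le k_v/48$, so $\ip{k_v}{2\alpha}\le a(1-e/2)+e/48$. Also $\bar\rho=1-a^2/2\le2(1-a/2)^2$. If $a\ge0.1$, it follows that
\begin{equation}\label{one}
\rho(v)\ge(1+e/99)\sqrt{\bar\rho/2}.
\end{equation}
If $a<0.1$, then \eqref{one} holds because $\rho(v)\ge0.95$.

Extend $\rho$ bilinearly to sets $J$ of indices, with weights $p_u$. The form $x_0x'_0-\frac12\ip x{x'}$ is Lorentzian, so $\rho$ satisfies the reverse Cauchy--Schwarz inequality. Let $a_1,a_2,a_3$ be $\rho(J,J)$, $\rho(J,J^c)$, $\rho(J^c,J^c)$ divided by $\bar\rho$, and let $x=a_1+a_2=\sum_{u\in J}p_uc_u$. Then $a_1+2a_2+a_3=1$ and $a_1a_3\le a_2^2\le4a_1a_3$, the last since $1/2\le\rho(u,u')\le1$. Hence
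\[
(1-x)^2=a_3+a_2^2-a_1a_3\ge a_3,\qquad x^2=a_1+a_2^2-a_1a_3\le a_1(1+3(1-x)^2).
\]
As $x^2(1+3(1-x)^2)\le1$, we get $a_1\ge x^4$. Therefore
\begin{equation}\label{two}
\rho(v,J)\ge\sqrt{\rho(v,v)\rho(J,J)}\ge x^2\sqrt{\bar\rho/2}.
\end{equation}

\step{The splitting.} For fixed $v$, \eqref{split} is a transportation problem, and we check its Hall conditions. Those not involving $s_v$ follow from $\rho(u,v)/2\le c_u\rho(v)$, which holds by \eqref{one}. The condition for $s_v$ together with the $t_{uv}$, $u\notin J$, is $\int(xM_v-c_v\kappa)_+\le\rho(v,J)/2$. Using $(P-R)_+\le P^2/(4R)$ where the integrand is positive, and then \eqref{one} and \eqref{two}, we obtain
\[
\int(xM_v-c_v\kappa)_+\le\frac{x^2(1+e/99)\bar\rho}{4\rho(v)}\le\frac{\rho(v,J)}2.
\]
This proves \eqref{split}.

\step{The flows.} Fix $u$, and put $s=s_u/c_u$, $t=\E_vt_{uv}/c_u$ and $h=1-\alpha^2-s-t$. Then $s\le\kappa$, $t\le2\alpha(1-\alpha)$ and $h\ge0$. Moreover $\int s=\int t=\bar\rho/2=\frac12-\int\alpha^2$. Give each $y$ a source, a sink and a transit copy, with capacities $s$, $t$ and $(1-\mu_0)h$ times $m(y)$, and connect the copies along the edges of $\Gamma$. By the max-flow min-cut theorem, there is a cut $A,A'$ such that the maximum flow is at least
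\[
\int_{V(\Gamma)\setminus A}s+\int_{V(\Gamma)\setminus A'}t+(1-\mu_0)\int_Qh.
\]
We claim that this is at least $\bar\rho/2-\tau$. In case (a), this holds because $s,t\le0.99$ are supported on $Z$ and $h=1$ outside $Z$. In case (b), the sum is at least $(1-\mu_0)\int_Q(1-\alpha^2)\ge(1-\mu_0)(\bar\rho/2+\mu_0)\ge\bar\rho/2$. In case (c), both $s$ and $t$ have integral at most $3\cdot10^{-4}$ over the relevant side, while $h+s$ and $h+t$ are at least $0.009$ on $Q$.

Decompose the flow into walks and multiply it by $p_uc_u$. Share the walks ending at $y$ among the indices $v$ in proportion to $p_vt_{uv}(y)$. The first two bounds follow from \eqref{split}. The third holds because $\E_uc_uh=1-\alpha^2-2\alpha(1-\alpha)=(1-\alpha)^2$.
\end{proof}

Suppose now that $k\ge0$ is a symmetric function supported on the edges of $\Gamma$, with $\int k(u,\cdot)^2\le1$ for all $u$. Put $\deg(u,Y)=\int_Yk(u,\cdot)$, so that $\deg(u,Y)\le\sqrt{m(Y)}$. For a set $Z$, let $Z^\circ=\{u\in Z:\deg(u,Z)\ge1\}$. Call $Z$ \emph{$\tau$-linked in $\Gamma$} if every cut with $m(Q)<\frac12-\mu_0-\tau$ satisfies (a), possibly after exchanging $A$ and $A'$. Given $\theta>0$, call $y\in Z\setminus Z^\circ$ \emph{weak} if $\deg(y,Z^\circ)\le\theta^2$.

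\begin{lemma}\label{centre}
Let $\tau,\eps\ll\theta\ll1/\Lambda\ll\mu\le\mu_0$, and let $D\subseteq V(\Gamma)$ have mass at most $5\sqrt\eps$. Suppose that a nonempty $\tau$-linked set $Z$ satisfies
\[
m(Z\setminus Z^\circ)\le\min\{(1-\mu)m(Z^\circ),\ 6+10^{-30}m(Z)\}.
\]
Then, for some such set $Z$, there are $z\notin D$, a function $0\le b\le1-\mu/4$ supported on $Z^\circ\setminus D$, and functions $k_u\le k(u,\cdot)$ which satisfy the hypotheses of Lemma \ref{lp} with $p_u=2b(u)k(z,u)m(u)$. Moreover, $b\,k(z,\cdot)\le\Lambda$, and each $k_u$ has integral at most $\theta$ over the weak vertices.
\end{lemma}
\begin{proof}
We always have $\alpha\le\max b$, by the Cauchy--Schwarz inequality. Only cuts with $\frac12-\mu_0-\tau\le m(Q)\le0.6$ need checking, and (b) holds for them if $\int_{A\cup A'}\alpha^2\ge3\mu_0$. For such cuts, each $k_u$ has integral at least $1-\sqrt{0.6}>0.22$ outside $Q$.

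Let $Z_1$ consist of those $u\in Z^\circ$ with degree at least $1-\theta$ into the non-weak part of $Z$. Double counting gives $m(Z^\circ\setminus Z_1)\le\theta m(Z\setminus Z^\circ)$. For $u\in Z_1$, we choose $k_u\le k(u,\cdot)$ on $Z$ with integral $1$, using weak vertices last. We support $b$ on $Z_1\setminus D$ and put $b(u)=0$ when $k(z,u)>\Lambda$. The last restriction costs $z$ degree at most $1/\Lambda$.

Suppose first that $m(Z)<10^{30}$. Averaging over $Z\setminus D$ gives a $z$ with $\deg(z,Z^\circ)\ge\frac12+\mu/5$. Its degree into the permitted support is at least $\frac12+\mu/6$, so a constant $b$ works. Then $\int_{A\cup A'}\alpha^2\ge0.11^2/10^{30}\ge3\mu_0$.

Otherwise replace $Z$ by a minimal subset with $m(Z)\ge10^{30}$ and $m(Z\setminus Z^\circ)\le6+10^{-30}m(Z)$. Every separation of order at most $0.6$ has a \emph{small} closed side, containing mass less than $10^{30}$ of $Z$. Indeed, if not, the intersection of $Z$ with one of the closed sides contradicts minimality.

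Put $Z_0=Z$ and $Z_{i+1}=\{u\in Z_i:\deg(u,Z_i)\ge1-10^{-5}i\}$ for $1\le i\le4$. Each vertex of $Z_i\setminus Z_{i+1}$ has degree at least $10^{-5}$ into $Z_{i-1}\setminus Z_i$, and each vertex of the latter set has degree less than $1$ into $Z_i$. So $m(Z_i\setminus Z_{i+1})\le10^5m(Z_{i-1}\setminus Z_i)$, and $m(Z_5)\ge m(Z)/2$.

Suppose that some separation of order at most $0.6$ has a small closed side $A_1\cup Q_1$ with $m(A_1\cap Z_3)\ge10^{-5}$. By averaging, some $z\in Z_2\setminus D$ has $\deg(z,A_1\cap Z_3)\ge0.9\cdot10^{-35}$. Choose $b\le0.6$ so that $b\,k(z,\cdot)$ has integral $1/2$, of which at least $10^{-36}$ lies on $A_1\cap Z_3$. For any $Q$ of mass at most $0.6$, the integral of $\alpha$ over $(Z\cap(A_1\cup Q_1))\setminus Q$ is then at least $0.22\cdot10^{-36}$. This gives (b).

If there is no such separation, take $z\in Z_5\setminus D$ and $b\le0.6$ supported on $Z_4$, and let each $k_u$ use $Z_3$ first. In a cut with $m(Q)\le0.6$, a vertex of $A\cap A'$ has all its neighbours in $Q$ and so lies outside $Z^\circ$. Hence (c) holds with $Z'=Z_3$.
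\end{proof}

\paragraph{Regular partitions.}
We need a strong form of the Frieze--Kannan regularity lemma \cite{FK}. For related counting arguments in $C_4$-free graphs, see Conlon, Fox, Sudakov and Zhao \cite{CFSZ}. From now on $\|\cdot\|$ is the Euclidean or the operator norm. The adjacency matrix $\A$ of a $C_4$-free graph with maximum degree $O(d)$ satisfies
\begin{equation}\label{norm}
\|\A g\|^2\le\|g\|_1^2+O(d)\|g\|^2.
\end{equation}

\begin{lemma}\label{reg}
Let $\gamma>0$, and consider two $C_4$-free graphs on a bounded vertex set which is divided into $O(1)$ parts. After deleting at most $\gamma d^3$ edges, we can ensure that all degrees are $O(d)$ and refine the partition into $O(1)$ \emph{classes}, and further into \emph{fine classes} of size $d^{2-o(1)}$, as follows. In each graph, every remaining edge lies in a \emph{good pair}: two classes of size $\Theta(d^2)$ with density $p=\Theta(1/d)$, whose adjacency matrix $\A$ and its average $\bar\A$ over the fine classes satisfy
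\begin{enumerate}
\item[(R1)] $\|\A-\bar\A\|=o(d)$;
\item[(R2)] the entries of $\bar\A/p-1$ have mean square at most $\gamma^2$;
\item[(R3)] for each $\xi>0$, $\bar\A$ is within $\xi d$ in Frobenius norm of a matrix with $O_\xi(1)$ constant blocks.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{c4}, few edges meet vertices of degree more than $\Delta d$ when $\Delta$ is a large constant. Delete them. Let the energy of a partition be $d^{-2}$ times the sum of the squared Frobenius norms of the averaged adjacency matrices. By \eqref{c4}, it is at most a fixed constant for all partitions with $o(d)$ parts.

Choose $O(1)$ classes of small mass whose limiting energy is within $\gamma'\ll\gamma$ of the supremum over all partitions with $O(1)$ parts. A discrepancy of $\xi d^3$ edges between two sets allows a refinement which raises the energy by $\Omega(\xi^2)$. Repeated refinement therefore gives a chain of partitions whose discrepancies tend to zero and whose energies converge. Move along this chain slowly with $d$, absorbing negligible parts, to obtain the fine classes. Convergence of the energies gives (R3). Splitting a unit vector into a part with entries $O(1/d)$ and a part with support of small mass, and using \eqref{norm} on the second part, gives (R1). Finally, delete the edges inside classes, in pairs of very low density, and in pairs violating (R2). The last kind are few because the energy has risen by at most $2\gamma'$.
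\end{proof}

By (R1) and (R2), subsets containing more than a proportion $2\gamma$ of the two classes of a good pair span at least a third of the number of edges predicted by $p$. By \eqref{c4}, a class of average degree $t=\Theta(d)$ forms good pairs with classes of total size at least $(1-o(1))t^2$. Delete the few edges at vertices whose degree is well above the average in their class, and make each good pair complete. With a smaller $\gamma$ in Lemma \ref{reg}, this proves the following.

\begin{lemma}\label{blow}
Let $X$ be a bounded $C_4$-free graph and let $\gamma>0$. There are a constant $\zeta>0$, a spanning subgraph $X'$ missing at most $\gamma d^3$ edges of $X$, and a graph $\hat X\supseteq X'$ on $V(X)$ consisting of complete bipartite graphs between $O(1)$ classes, such that
\begin{enumerate}
\item[(B1)] $d_{\hat X}(v)\ge(1-\gamma)d_{X'}(v)^2$ for every $v$;
\item[(B2)] two disjoint sets with at most $\zeta d^3$ edges of $X$ between them have no edge of $\hat X$ between them after at most $\gamma d^2$ vertices are removed.
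\end{enumerate}
\end{lemma}

\paragraph{Routing in a bounded graph.}
Let $X,R$ be edge-disjoint bounded subgraphs of $G_0$. Take disjoint paths of $G_0$, each meeting $X$ only in its first vertex and $R$ only in its last. Adding these paths to $X\cup R$ and contracting them gives a \emph{host}. A set $Z\subseteq V(X)$ is \emph{$\tau$-linked in the host} if there is a constant $\zeta>0$ such that
\[
m(Q)+\tau\ge\min\{\tfrac12-\mu_0,\ m(Z\setminus A),\ m(Z\setminus A')\}
\]
for every partition $(A,Q,A')$ of the host with at most $\zeta d^3$ edges between $A$ and $A'$. In the following lemma, it is important that the constants do not depend on the mass of the host.

\begin{lemma}\label{host}
Let $\delta\ll\eps\ll\tau\ll\mu\le\mu_0$. No host has a $\tau$-linked set $Z$ with a subset $W$ of mass at least $0.1$ such that every vertex of $W$ has at least $(1-\delta)d$ neighbours in $X[Z]$ and
\[
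m(Z\setminus W)\le\min\{(1-\mu)m(W),\ 5+10^{-31}m(Z)\}.
\]
\end{lemma}
\begin{proof}
Suppose otherwise. Put $\sigma=\mu_0\mu^2/300$ and $d'=(1-2\delta)d$, and choose $\tau\ll1/q\ll\theta\ll1/\Lambda\ll\sigma$. Apply Lemma \ref{reg} to the edges of $X$ and of $R$ in the host, refining $Z$, $W$ and $D_0\cap V(X)$. Take $\gamma$ small in terms of all other constants, including $\zeta$ and the mass of the host.

Let $\Gamma$ be the graph of good pairs on the classes of size $\Theta(d^2)$. On a pair which is good for both graphs, we use only the edges of $X$. Give a class $y$ the mass $\lim|y|/d'^2$, and let $k(u,y)$ be the limit of $d'$ times the density of $X$ between $u$ and $y$. By \eqref{c4}, $\int k(u,\cdot)^2\le1$. The set $Z^\circ$ contains all of $W$ except mass $O(\gamma/\delta)$, and in particular $m(Z)\ge1$.

The set $Z$ is $2\tau$-linked in $\Gamma$. Indeed, suppose that a cut with $m(Q)<\frac12-\mu_0-2\tau$ has mass more than $w=m(Q\setminus Z)+2\tau$ of $Z$ in both $A$ and $A'$. Since $m(Z\setminus Q)>2w$, the vertices in the classes of $A\cap A'$ can be shared so that both sides keep this property. This contradicts linkedness in the host. We may thus apply Lemma \ref{centre}, with $\mu/2$ and $2\tau$, and then Lemma \ref{lp}. From now on $Z$ is the set given by Lemma \ref{centre}. Discarding routes of total weight at most $\tau$, we may assume that their lengths are bounded independently of $\gamma$.

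\step{Step 1: counting paths.} For each class $u$ with $b(u)>0$, turn each edge of $X$ from $u$ to a class $y$ into an \emph{arc} with probability $k_u(y)/k(u,y)$. A vertex \emph{covers} the heads of its arcs. \emph{Mark} each vertex of class $u$ with probability $b(u)$, and \emph{reserve} each vertex of the host with probability $\mu_0$. Choose $z_1,z_2$ uniformly from the class $z$. All these choices are independent. Let $C_i$ be the set of marked neighbours of $z_i$ in $X$.

There are three kinds of \emph{object}. An \emph{open pair} is any pair in $C_1\cup C_2$, except one with a vertex in each $C_i$ whose members cover a common vertex. An \emph{end} is a vertex covered exactly once by $C_1\cup C_2$. A \emph{free vertex} is neither covered by $C_1\cup C_2$ nor reserved. The type of an object records its classes and, for an end, the class of the covering vertex. The densities predict $N(o)$ objects of the type of $o$, where $N(o)/d'^2$ is the corresponding bound in Lemma \ref{lp}; for a pair, we add the bounds over the distinct orders of its two classes.

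A \emph{copy} of a route $\omega$ is a walk $u\,x_0\cdots x_r\,v$ through its classes, where now $u,v$ denote vertices forming an open pair, $x_0,x_r$ are ends covered by $u,v$ respectively, and the other $x_i$ are free. Let $N_\omega=\Theta(d^{r+2})$ be the predicted number of copies. Fix a position in the route, either the pair or one $x_i$, and let $n_\omega(o)$ count the copies with $o$ in that position. We claim that, summing over the objects of the appropriate type,
\begin{equation}\label{copies}
\E\sum_o\Bigl|n_\omega(o)-\frac{N_\omega}{N(o)}\Bigr|=O_{r,\mu}(\gamma)N_\omega,
\end{equation}
and that the number of objects of each type has expected relative error $O_\mu(\gamma)$.

Let $\A,\A'$ denote matrices of edges or arcs of good pairs, or their transposes. With high probability, (R1) holds for the arcs too, since the random error has norm $O(\sqrt{d\log d})$, and the marked and reserved vertices have the expected density in every fine class. Below, ``most'' means all but a proportion $o(1)$. A matrix with entries $O(1)$ is \emph{null} if its sum over every submatrix is $o(1)$ times the total number of its entries. We use three facts.
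\begin{enumerate}
\item[(C1)] By \eqref{norm}, each row of $\A\A'$ has norm $O(d)$. So only $o(d^2)$ walks of length two from a given vertex end in a given set of size $o(d^2)$.
\item[(C2)] By (R1) and (R3), $\A$ is within $\xi d$ of a matrix with $O_\xi(1)$ constant blocks. Thus the vectors $\A g/d$ with $\|g\|=O(d)$ lie within $\xi d$ of $O_\xi(1)$ fixed vectors with entries $O_\xi(1)$. Also $\|\A g\|=o(d^2)$ when $g$ is the entrywise product of a fixed vector with entries $O(1)$ and most rows of a null matrix, or the product of most pairs of its rows.
\item[(C3)] The restriction of a null matrix to $N(v)\times N(v')$ is null for most $v,v'$. To see this, apply (C2) to products of pairs of rows, use the Cauchy--Schwarz inequality, and repeat with the transpose.
\end{enumerate}

Let $\Phi(z_i,x)$ indicate that $C_i$ covers $x$, and let $\Psi(u,v)$ indicate that $u,v$ cover a common vertex. Off the diagonal, each is a sum of products of two matrices $\A$, with the marks as weights in the case of $\Phi$. By (R1), they differ from the corresponding products of averaged matrices by null matrices $\Phi^\circ$ and $\Psi^\circ$. The conditions on a copy are expressed by factors $1-\Phi(z_i,x_j)$, by one factor $1-\Psi(u,v)$ when $u,v$ lie in different sets $C_i$, and by vertex weights. We show that all matrices can be replaced by their averaged versions, with total error $o(d^{r+2})$ over the objects.

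Suppose that the object is a vertex. To bound the sum of absolute errors, attach to it an arbitrary sign depending also on $z_1,z_2$. We first remove $\Psi^\circ$. If $r\ge2$, split the walk at $x_1$. By (C1) and (C3), for most $z_1,z_2$ the term containing $\Psi^\circ$ is at most
\[
\|\Psi^\circ|_{C_1\times C_2}\|\cdot O(d^{3/2})\cdot O(d^{r-1/2})=o(d^{r+2}).
\]
If $r=1$, say the object is $x_0$ and $u\in C_1$. Fix $z_1,u,x_0$, and sum over $z_2\in N(v)$ first. By (C1) and (C2), the resulting function of $v$ may be replaced by one of boundedly many fixed functions. The sum over $v\in N(x_1)$ of such a function times $\Psi^\circ(u,v)$ is negligible for most $u,x_1$, by (C2), and (C1) disposes of the other pairs. With $\Psi^\circ$ removed, fix $z_1,z_2$. By (R3), summing over $u,v$ only produces weights on $x_0,x_r$. The count is now a product of matrices $\A$ and diagonal matrices with entries $O(1)$. We replace the former by (R1), and then remove the terms $\Phi^\circ$ for most $z_1,z_2$ by (C2).

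Suppose that the object is a pair and $r\ge2$. Fix $z_1,z_2,v$. The vector counting continuations from $x_1$ has norm $O(d^{r-1})$, and $x_0$ determines $u$. By (R1), averaging the matrix on $x_0x_1$ costs $o(d^{r+1})$ in total over $u$. By (R3), the count then splits into products of a function of $u$ and a function of $v$, which are estimated as in the vertex case.

Finally, suppose that the object is a pair and $r=1$. If $u\in C_1$ and $v\in C_2$, fix $u,v,z_1$. For most $u,v$, the matrix $\Phi^\circ$ is null on $N(v)\times N(u)$, so by (C1) the term $\Phi^\circ(z_2,x_0)$ can be removed. The same applies to $\Phi^\circ(z_1,x_1)$. If instead $u,v\in C_1$, fix $z_2$. In either case the remaining weights on $x_0,x_1$ can be treated as fixed, and the distribution of $(u,v)$ is at most a constant times the uniform one. For fixed $v$, (C1) and (R1) allow us to average the matrix on $ux_0$ for most $u$. The count splits as before, and (R1) and (C2) finish the replacement. The same arguments apply to the objects alone.

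It remains to compare the averaged count with the prediction. The vertices $z_1,z_2,u,x_0,\dots,x_r,v$ form a configuration of maximum degree two. By (R2) and the Cauchy--Schwarz inequality, the product of the ratios $\bar\A/p$ over its edges differs from $1$ by $O_r(\gamma)$ in mean. The averaged versions of $\Phi$ and $\Psi$ are $O(1)$ and differ from their predicted values by $O(\gamma)$ in mean. Since $1-\alpha\ge\mu/8$ and $\rho\ge1/2$, this proves \eqref{copies}.

\step{Step 2: most of the paths.} Give each copy of $\omega$ the weight of $\omega$ times $d'^2/N_\omega$, which is $O(d^{-r})$. By Lemma \ref{lp} and \eqref{copies}, with probability at least $0.99$ the total excess over $1$ at the objects is at most $\tau d^2$. Discard the copies which repeat a vertex, or in which two vertices two steps apart have more than $\log d$ common neighbours in the host. By (C1), they have weight $o(d^2)$. Two objects now lie in $O(d^{r-1}\log^2d)$ copies of a route. After removing the excess, Lemma \ref{kahn} gives copies with disjoint objects which use all but $O(\tau)d^2$ open pairs.

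Enlarge the marked set at random, so that the probabilities become $(1+2\tau)b\le1-\mu/9$, and let $C\supseteq C_1\cup C_2$ be the resulting set of neighbours of $z_1,z_2$. All but $\delta d$ of the candidates for $C$ have between $(1-3\delta)d$ and $d$ arcs. Extend their sets of heads to sets $N^+(u)$. Apply Lemma \ref{escape} to these candidates, with $2q$ in place of $q$ and $Y=V(X)\cap L$, to obtain $B$ and $T$. We fix an outcome for which all the estimates so far hold, together with the analogous counts of vertices covered by $C$.

The sets $B$ and $C_1\cup C_2$ differ in $O(\tau)d$ vertices. Expand the paths $x_0\cdots x_r$ of our copies into paths of $G$. Keep those which connect private terminals of an unjoined pair in $B$ and otherwise avoid $B\cup T$. These \emph{main paths} serve all but $O(\tau)d^2$ unjoined pairs. In each main path with nonempty interior, choose an interior vertex incident with one of its edges from $X\cup R$, and call it the \emph{gate}.

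\step{Step 3: the reservoir.} The \emph{reservoir} consists of the reserved vertices of the host which are not covered by $C$ and whose vertices in $G$ avoid $B\cup T$. We view it also as a subset of $V(G)$. It is disjoint from the main paths. It has density at least $2\sigma$ in every class, apart from classes of total mass $O(\delta/\sigma)$. Since $m(Z^\circ)\ge m(Z)/2$, Lemma \ref{small} applies with $\sigma^3$ to its vertices in $X[Z]$. Let $H$ be the resulting set.

Call a terminal \emph{ordinary} if it is covered by $B\setminus\{z_1,z_2\}$. Say that $Q$ \emph{hides} an ordinary terminal or a gate if this vertex does not reach $H$ through the reservoir minus $Q$. Give ordinary terminals weight $400$ and gates weight $\theta$. We claim that
\begin{equation}\label{hide}
\text{every $Q$ with $m(Q)\le\theta^5$ hides weight at most $|Q|/2+\sqrt\delta\,d^2$.}
\end{equation}

Let $\hat Q$ be the set of classes in which the reservoir vertices avoiding $Q$ have density less than $\sigma$. Then $m(\hat Q)\le2m(Q)/\sigma+O(\delta/\sigma)\le\theta^4$. By linkedness, one component of $\Gamma-\hat Q$ contains all of $Z$ except mass $m(\hat Q)+2\tau$. Call its classes \emph{live}. Every class of $Z^\circ$ has a live neighbour along edges of $X$, so it is live or lies in $\hat Q$. By the property of good pairs, one component of the reservoir minus $Q$ contains all of this set in each live class, except for a proportion $O(\gamma)$ of the class. This component meets $H$. In any class forming a good pair with a live class, all but a proportion $2\gamma$ of the vertices have a neighbour in it along that pair. We may ignore the exceptions.

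If an ordinary terminal is hidden, its class therefore has all its $X$-neighbours from $Z^\circ$ in $\hat Q$. So its class is weak, and it is covered from a class in $\hat Q$. By Lemma \ref{centre}, there are at most $(3\Lambda\theta m(\hat Q)+\delta)d^2$ such terminals. If a gate is hidden, its copy has a vertex $x_i$ or $u$ in a class of $\hat Q$. There are at most $(4\Lambda m(\hat Q)+\delta)d^2$ such gates. This proves \eqref{hide}.

Let $Q_0$ be a largest set of mass at most $\theta^5$ which hides weight at least $|Q_0|$. By \eqref{hide}, both $|Q_0|$ and the weight it hides are at most $2\sqrt\delta\,d^2$. Discard the main paths whose gates it hides. Call a terminal \emph{exceptional} if it is hidden by $Q_0$ or is not ordinary. There are at most $\sqrt\delta\,d^2$ of these. By maximality, any $Q$ with $m(Q)\le\theta^5/2$ hides at most $|Q|/400$ of the other terminals and at most $|Q|/\theta$ of the remaining gates.

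\step{Step 4: the remaining paths.} By Lemma \ref{escape} and Menger's theorem, each exceptional terminal has $q$ paths to $H$ which otherwise avoid $B\cup T$, all disjoint apart from their starts. We reroute them by the stable matching method of Conforti, Hassin and Ravi \cite{CHR}. Move a token along each of these paths. When a token arrives at a main path, the main path holds whichever of this token and its previously held token is nearer to its gate, and the other token resumes its journey. Finally, move each held token along its main path to the gate. No token has visited a vertex nearer to that gate, so the traced paths are still disjoint. Discard the main paths holding a token; there are at most $q\sqrt\delta\,d^2$ of them. The traced paths avoid all other main paths.

Let $F$ be the set of vertices outside $B\cup T$ and the remaining main paths, and let $m(Q)\le\theta^5/2$. If an exceptional terminal does not reach $H$ through $F\setminus Q$, then each of its $q$ traced paths meets $Q$ or ends at a hidden gate. So at most $|Q|/400+(1+1/\theta)|Q|/q\le|Q|/100$ terminals fail to reach $H$. Assign distinct unused private terminals to the $O(\tau)d^2$ unjoined pairs without a main path. Lemma \ref{small} connects them through $F$. Hence $G$ contains a subdivision of $K_{d+1}$, a contradiction.
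\end{proof}

\paragraph{Pieces.}
Let $K$ be a large constant. Subdivide every edge of $G_0$ into two \emph{half-edges}. Give the original vertices weight $1/d^2$ and the midpoints weight $K/d^3$. A \emph{piece} is a set $P$ of half-edges. Its boundary $\partial P$ consists of the vertices and midpoints incident with half-edges both in and outside $P$, and $f(P)$ is the weight of $\partial P$. The function $f$ is symmetric and submodular. An edge whose midpoint lies in $\partial P$ is \emph{dangling}. Let $V(P)$ be the set of original vertices incident with $P$, and put
\[
W(P)=(V(P)\cap L)\setminus\partial P,\qquad w(P)=m(W(P)).
\]
Note that $m(V(P))\le w(P)+f(P)+3\eps$. Call $P$ \emph{$\tau$-tight} if $f(P_1)\ge f(P)-\tau$ for every $P_1\subseteq P$ with $w(P_1)\ge(w(P)-f(P))/2$.

The next lemma uses a second piece to make the boundary of the first behave like a clique.

\begin{lemma}\label{pieces}
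Let $1/K\ll\delta\ll\eps\ll\tau\ll\mu\le\mu_0$. There are no disjoint bounded pieces $P,P'$, with $P'$ possibly empty, such that
\begin{itemize}
\item $w(P)\ge0.2$ and $f(P)\le\min\{4,(1-\mu)w(P)\}$;
\item $P'$ is $\tau$-tight and $f(P')\le4$;
\item $f(Y)\ge f(P)-\tau$ for every piece $Y\supseteq P$ disjoint from $P'$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose otherwise. Let $X$ and $R$ be the graphs on $V(P)$ and $V(P')$ formed by the edges with both halves in the respective piece. Put $S=V(P)\cap\partial P$. Apply Lemma \ref{blow} to both graphs with $\gamma\ll1/K$.

For $v\in V(R)$, let $\omega(v)$ be the weight of the elements of $\partial P'$ among $v$ and the midpoints of its half-edges in $P'$. Then $\sum_v\omega(v)=f(P')$. Also $\sum_v(\omega(v)-d^{-2})_+\le\tau$, since otherwise removing the dangling half-edges at the vertices with $\omega(v)>d^{-2}$ would contradict tightness.

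By the max-flow min-cut theorem, there is a flow of value at least $f(P)-\tau$ from $\partial P$ to $\partial P'$, running outside both pieces, with the weights as capacities. Keep the part starting in $S$, extend it from midpoints into $V(R)$, and reduce the amount $x(v)\le\omega(v)$ ending at each $v$ to at most $d^{-2}$. Its value is at least $m(S)-2\tau$. We may assume that it uses the trivial path at each vertex of $V(X)\cap V(R)$. By integrality, we obtain disjoint paths from all of $S$ except mass $3\tau$ to a set $S'\subseteq V(R)$, whose mass in each class of $\hat R$ agrees with that of $x$ up to $O(d^{-2})$. These paths define a host.

We claim that every separation $(A,Q,A')$ of $\hat R$ satisfies
\begin{equation}\label{switch}
m(Q)+2\tau\ge\min\{m(S'\setminus A),m(S'\setminus A')\}.
\end{equation}
Suppose not. Moving a vertex out of $Q$ preserves the violation, so we may assume that $Q$ is a union of classes. A class meeting both $A$ and $A'$ has all its neighbours in $Q$. We can redivide such classes so that the violation holds, up to $o(1)$, with $x$ in place of the mass on $S'$. Let $P_A\subseteq P'$ consist of the half-edges at $A$ and the other halves of the edges of $R$ from $A$ to $Q$. Then
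\[
f(P_A)\le f(P')-\omega(A'\cup Q)+m(Q)+K\gamma<f(P')-\tau,
\]
and similarly for $P_{A'}$. Since $w(P_A)+w(P_{A'})\ge w(P')-m(Q)\ge w(P')-f(P')$, this contradicts tightness.

Let $D$ be the set of vertices of $X-S$ with degree less than $(1-\delta)d$ in $X'$. Then $m(D)\le4\eps$. Make $S$ a clique in $\hat X-D$, and apply Lemma \ref{lean} with $k=\lfloor(\frac12-\mu_0)d^2\rfloor$. We may assume that no bag contains another. If there is only one bag, take it, and let $W=W(P)\setminus D$. Otherwise root the tree at a bag containing $S$, take a leaf bag other than the root, and let $W$ be the part of this bag outside its adhesion set. By (B1), this leaf bag has mass at least $1-5\eps$, so $m(W)\ge1/2$. Let $Z$ be the chosen bag together with $D$. In both cases $Z$ and $W$ satisfy the degree and mass conditions of Lemma \ref{host} with $\mu/2$.

Consider a partition $(A,Q,A')$ of the host with few edges between $A$ and $A'$. By (B2), after moving mass $2\gamma$ into $Q$, it separates both $\hat X$ and $\hat R$. By \eqref{switch}, we may assume that $m(S\cap A)\le m(Q\setminus V(X))+5\tau$. Restricting to $V(X)$ and moving $S\cap A$ into $Q$ thus gives a separation of $\hat X$ with the clique on $S$, of order at most $m(Q)+5\tau$. By Lemma \ref{lean}, $Z$ is $6\tau$-linked in the host. This contradicts Lemma \ref{host}.
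\end{proof}

\section{Proof of Theorem \ref{main}}
\begin{proof}[\bfseries Proof of Theorem \ref{main}]
Choose constants, with $J$ and $1/\lambda$ integers, such that
\[
\frac1{M_3}\ll\vartheta\ll\frac1J\ll\iota\ll\frac1{M_2}\ll\lambda\ll\frac1M\ll\eta\ll\frac1{M_1}\ll\frac1K\ll\delta\ll\eps\ll\tau\ll\mu_2\ll\mu_1\ll\mu_0.
\]
Call a piece \emph{large} if $w(P)\ge\mu_2^2$. Every vertex of $L$ has at least $d/3$ neighbours in $L$, and $P$ has at most $f(P)d^3/K$ dangling edges. Lemma \ref{count} therefore gives two facts. If $P$ is large and $f(P)\le4$, then $w(P)+f(P)\ge1-6\eps$. If $P$ is not large, then $f(P)\ge w(P)$.

Call $P$ \emph{thin} if it is large, $w(P)\le M_3$ and $f(P)\le\min\{4,(\frac12-\mu_2)w(P)^\tau\}$. A thin piece has $w(P)\ge1/2$ and $f(P)\le(1-\mu_2)w(P)$. A large piece with $w(P)\le M_3$ is thin if $f(P)\le\frac12-2\mu_2$, or if $w(P)\ge M_1$ and $f(P)\le4$.

\begin{claim}\label{cl1}
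There is a piece $P^*$ with $w(P^*)>M_3$ and $f(P^*)\le8$ such that no thin piece $P$ has $V(P)\subseteq W(P^*)$.
\end{claim}

Call a thin piece \emph{extremal} if no large subset has a smaller value of $f/w^\tau$. Every thin piece contains an extremal one. An extremal piece $P$ is $\sqrt\tau$-tight, because $(w(P)-f(P))/2\ge\mu_2w(P)/2$.

Split an extremal piece $P$ into $P_1,P_2$ with $w(P_1)\le w(P_2)$. Let $s\le\min\{f(P_1),f(P_2)\}$ be the weight of the vertices and midpoints outside $\partial P$ which are incident with both parts. If $f(P_2)<f(P)$, then $w(P_2)\ge\mu_2w(P)/2$, and extremality gives
\begin{equation}\label{gain}
f(P)-f(P_2)\le\frac{2\tau}{\mu_2}\cdot\frac{f(P)}{w(P)}\,(w(P_1)+s)\le\frac{4\tau}{\mu_2}f(P_1).
\end{equation}
Here we used $f(P_1)\ge f(P)w(P_1)/w(P)$, which holds whether or not $P_1$ is large.

Take a maximal family of extremal pieces with disjoint sets $V(P)$. Suppose first that it has at least two members. For a subfamily $I$, minimize $f$ over the pieces which contain the members of $I$ and avoid the other members. This defines a symmetric submodular function of $I$. By Lemma \ref{pendant}, there are members $P_0,P'$ and a piece $P\supseteq P_0$ avoiding the other members, such that $f(P)\le f(Y)$ whenever $Y$ contains $P_0$, avoids $P'$ and splits no member. In particular $f(P)\le f(P_0)$.

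Now let $Y\supseteq P$ avoid $P'$, with $f(Y)\le4$. In every member split by $Y$, move the part with smaller $w$ to the side of the other part. By \eqref{gain}, each move raises $f(Y)$ by at most $12\tau/\mu_2$ times the weight incident with both parts. These weights belong to disjoint subsets of $\partial Y$. Hence $f(Y)\ge f(P)-\sqrt\tau$. By Lemma \ref{pieces}, $P$ cannot be bounded, so $P^*=P\setminus P_0$ has $w(P^*)>M_3$ and $f(P^*)\le8$.

If the family has at most one member, let $P$ be the set of all half-edges. Lemma \ref{pieces} with $P'=\emptyset$ shows that $P$ is not bounded, and we remove the member, if any, to obtain $P^*$. In both cases the maximality of the family proves Claim \ref{cl1}.

\smallskip
A \emph{$\xi$-cell} is a pair $(F,S)$ of disjoint subsets of $W(P^*)$ such that every vertex of $F$ has at most $\xi d$ neighbours outside $F\cup S$. Its piece consists of the half-edges at $F$ and the other halves of the edges from $F$ to $S$. This piece has $w\ge m(F)$ and $f\le m(S)+K\xi m(F)$.

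\begin{claim}\label{cl2}
No $\eta$-cell has $0<m(F)\le M_3$ and $m(S)\le\eta m(F)$.
\end{claim}

Suppose that $(F,S)$ is such a cell. By Lemma \ref{count}, $m(F)\ge0.9$. Apply Lemma \ref{blow} to $X=G[F\cup S]$ with $\gamma\ll\eta$, and move to $S$ the vertices which lose more than $\eta d$ edges in $X'$. Then $s=m(S)\le2\eta m(F)$. Apply Lemma \ref{lean} to $\hat X$ with $k=\lfloor(\frac12-\mu_0)d^2\rfloor$. Every bag is $\tau$-linked in the host $X$.

Call a side of a tree edge \emph{tiny} if it has mass less than $0.1$ outside the adhesion set. By (B1), these vertices have degree less than $0.8d$ in $X'$, so they lie in $S$. The edges with no tiny side form a subtree $\mathcal T$. If there are no such edges, let $\mathcal T$ be a single node all of whose branches are tiny. The \emph{part} of a node $t\in\mathcal T$ is its bag together with the tiny sides attached to it. Assign each vertex of $S$ to one part containing it, and let $s_t$ be the mass assigned to $t$.

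The vertices of the bag of $t$ with fewer than $(1-\delta)d$ neighbours in that bag have mass at most $d_{\mathcal T}(t)/2+3s_t/\delta$. By Lemma \ref{host}, they form more than a proportion $10^{-31}$ of the bag. So the part of $t$ has mass at most $\delta^{-2}(d_{\mathcal T}(t)+s_t)$. In particular, $\mathcal T$ has more than one node.

Every leaf of $\mathcal T$ has $s_t\ge\mu_0/2$, as otherwise its part gives a large piece with $f\le\frac12-\mu_0/3$, contrary to Claim \ref{cl1}. We can therefore remove nodes of total degree $O(s/\mu_0)$ from $\mathcal T$, leaving $O(s/\mu_0)$ paths of nodes of degree two, each with $\sum s_t\le1$. The parts along such a path have a union of mass at most $3M_1$. Otherwise a subpath would give a piece with $M_1\le w\le3M_1$ and $f\le4$, again contrary to Claim \ref{cl1}. Altogether $m(F)=O(M_1s/\mu_0)<m(F)$, which proves Claim \ref{cl2}.

\step{A highly connected region.} Let $\Pi\subseteq P^*$ be minimal with $w(\Pi)>M_2$ and $f(\Pi)\le8/\lambda$, and put $V=W(\Pi)$. By Lemma \ref{count}, the vertices of $V$ with at least $\xi d$ neighbours outside $V$ have mass $O_{\xi,\lambda}(1)$. Taking $\xi=\eta$, Claim \ref{cl2} gives $m(V)>M_3$. Since $f(\Pi\cap P)+f(\Pi\setminus P)\le f(\Pi)+2f(P)$, minimality implies that
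\begin{equation}\label{side}
\text{if $f(P)\le4/\lambda$, then $w(\Pi\cap P)\le M_2$ or $w(\Pi\setminus P)\le M_2$.}
\end{equation}
By Lemma \ref{count} and Claim \ref{cl1}, every $\iota$-cell with $|F|\ge d^{3/2}$ and $m(F)\le M_2$ satisfies
\begin{equation}\label{cell}
m(F\cup S)\ge1-3\iota\qquad\text{and}\qquad m(S)\ge\tfrac12-3\mu_2.
\end{equation}

For a set $Y$, let $Y^+=Y\cup\{v:d_Y(v)\ge\vartheta d\}$. Put $Y_0=(V(G)\setminus V)\cup D_0$ and $Y_{j+1}=Y_j^+$ for $j\le4J+1$, except that we add some further vertices, of mass at most $2M_2$, when $j$ is $J$, $2J$, $3J$ or $4J$. These are specified below. By Lemma \ref{count}, all the masses $m(Y_j\cap V)$ are bounded independently of $M_3$.

The layers let us cut a bounded set into cells. Let $A,Q\subseteq V$ be disjoint, with $m(A\cup Q)\le2M_2$ and $N(A)\cap V\subseteq Q$. Call $j$ a \emph{gap} if $A\cup Q$ has mass at most $\iota$ in $Y_{j+1}\setminus Y_j$. Any $J-1$ consecutive indices include a gap. For gaps $j<j'$, put $\Omega=Y_{j'}\setminus Y_{j+1}$; we also allow $\Omega=V\setminus Y_{j+1}$. At most $4\vartheta M_2d^3$ edges go from $A\cap\Omega$ to $Y_j$ or beyond $Y_{j'+1}$. Thus we obtain an $\iota$-cell $(F,S)$ avoiding $Y_j$, with
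\begin{equation}\label{local}
F\subseteq A\cap\Omega,\qquad m((A\cap\Omega)\setminus F)\le\iota,\qquad m(S\setminus(Q\cap\Omega))\le3\iota.
\end{equation}

Consider the $\iota$-cells in $V$ with $m(S)\le\frac12+2\mu_2$ and $m(F)\le M_2$. Call such a cell \emph{fat} if $m(F)\ge\frac12+\mu_1$, and \emph{slim} otherwise.

\begin{claim}\label{cl3}
There are no two disjoint fat cells avoiding $Y_J$.
\end{claim}

By Claim \ref{cl1}, the pieces of two such cells are $5\mu_2$-tight, and they have $f\le\frac12+3\mu_2\le(1-\mu_1)w$. By Lemma \ref{pieces}, with $\mu_1$ and $6\mu_2$, some piece $P$ with $f(P)<\frac12-3\mu_2$ contains one of them and avoids the other. By \eqref{side}, we may assume that $A=W(P)\cap V$ has mass at most $M_2$. Ignore the dangling edges of $P$, and apply \eqref{local} with $Q=V\cap\partial P$, a gap $j<J$ and $\Omega=V\setminus Y_{j+1}$. Restoring the dangling edges, we get a large piece with vertices in $V$ and $f\le f(P)+\sqrt\iota$. This contradicts Claim \ref{cl1} and proves Claim \ref{cl3}.

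\smallskip
If some fat cell avoids $Y_J$, add it to $Y_{J+1}$. Then no fat cell avoids $Y_{J+1}$.

\step{The two stars.} For $i=1,2$, put $j=(i+1)J$ and choose $z_i\notin(Y_j^+)^+$. Choose $N^+(z_i)$ arbitrarily, let $U_i=N^+(z_i)\setminus Y_j^+$, and choose $N^+(u)$ arbitrarily for $u\in U_i$. Let $T_i^*$ be the union of these sets $N^+$, and add $z_i$ and $T_i^*$ to $Y_{j+1}$. Note that $|U_i|\ge(1-\vartheta)d$ and $m(T_i^*\cap Y_j)\le2\vartheta$.

Let $\mathcal F_i$ be a maximal family of slim cells with $m(F\cap T_i^*)\ge\iota$ whose sets $F$ pairwise share fewer than $d^{3/2}$ vertices. It has at most $2/\iota$ members. Apply Lemma \ref{escape} with $U=U_1\cup U_2$, $b=\frac12+\tau$, $q=2$ and a set $Y\subseteq V$ of mass $2M_2$. We obtain $B$, $T$ and $E$, and add $E$ to $Y_{4J+1}$. Let $T_i$ be the set of terminals of $z_i$ and $B\cap U_i$. By Chernoff's bound we may assume that
\begin{equation}\label{half}
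m(T_i)\le\tfrac12+2\tau,\qquad m(T_i\cap S)\le0.26\quad\text{for all }(F,S)\in\mathcal F_i.
\end{equation}

At most two members of $\mathcal F_i$ have $m(T_i\cap F)\ge0.21$. For such a member, let $A$ be the set of private terminals of $B\cap U_i$ in $F$, so that $m(A)\ge0.2$. Choose $\lceil(1-\iota)d\rceil$ edges from each vertex of $A$ into $F\cup S$, a set of mass at most $1+2\mu_1$. By \eqref{c4}, the numbers of chosen edges at the vertices of $F\cup S$ have total squared deviation at most $3\mu_1|A|^2$ from their mean, which is at least $0.99|A|/d$. So all of $F\cup S$ except mass $13\mu_1$ has at least $0.1d$ neighbours in $A$. Hence $A$ spans at least $0.009d^3$ edges.

Each of these edges connects the terminals of an unjoined pair. It shares a vertex or its pair with at most $3d$ other such edges. We can thus greedily choose $10^{-3}d^2$ edges in each of these members, all disjoint and serving distinct pairs. Call their ends \emph{matched}. Assign distinct unmatched private terminals to all other unjoined pairs, and let $X$ be the set of assigned terminals.

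\step{The expander.} Let $g$ be as in Lemma \ref{large}, and work in $G-Y_{4J+1}$. For $W\subseteq V\setminus Y_{4J+2}$, put
\[
\chi(W)=d^{-2}\sum_{v\in N(W)}\bigl(1+\min\{1,10d_W(v)/d\}\bigr).
\]
The whole set $V\setminus Y_{4J+2}$ satisfies $\chi(W)\le\eta g(m(W))$. Take a minimal nonempty $W$ with this property, and let $H$ be the graph induced on $W\cup N(W)$. Claim \ref{cl2} gives $m(W)>M_3$. We check (i)--(iii) of Lemma \ref{large} with $c=\eta/120$.

By minimality, deleting $t<|W|$ vertices of $W$ lowers $d^2\chi$ by at most $\eta t$, and each deleted vertex contributes at most $2$ afterwards. Deleting one vertex shows that it has fewer than $0.3d$ neighbours $v\in N(W)$ with $d_W(v)\le d/10$. This gives (ii). Deleting the neighbours of a set $S\subseteq N(W)$ shows that $S$ has at least $|S|/3$ neighbours in $W$. This gives (iii), by Hall's theorem.

For (i), consider a separation of $H$ of order $q'$, with $a=m(W\cap A)\le a'=m(W\cap A')$. If $a>0$ and $a'\ge M$, then
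\[
\eta g(a)+\eta g(a')<\chi(W\cap A)+\chi(W\cap A')\le\chi(W)+4q'\le\eta g(a+a')+5q'.
\]
Since $g(a+a')-g(a')\le2g(a)/3$, we get $q'\ge\eta g(a)/15$. This also holds if $a=0$, or if $a'<M$, when $q'\ge m(W)-2M$. By (iii), $m(A\cup Q)\le4(a+q')$, and (i) follows.

\step{The flow.} Let $F_0=V(G)\setminus(B\cup T\cup V(H))$. If the flow required by Lemma \ref{large} exists from $X$ through $F_0$, then $G$ contains a subdivision of $K_{d+1}$. So it does not exist. By the max-flow min-cut theorem, there are $X_0\subseteq X$, $Q\subseteq F_0$ and $Q'\subseteq V(H)$ with
\begin{equation}\label{cut}
|Q|+\lambda|Q'|<|X_0|,
\end{equation}
such that the set $A\supseteq X_0$ of vertices reached from $X_0$ through $F_0\setminus Q$ has $N(A)\subseteq Q\cup Q'\cup B\cup T$. Thus $m(N(A))\le4/\lambda$. Since $A$ avoids $H$, \eqref{side} gives $m(A\cap V)\le M_2$.

Suppose that $m(X_0)\le\lambda^2$. Then $m(Q\cup Q')\le\lambda$, and no vertex of $X_0$ reaches $Y\setminus(A\cup B\cup T)$ through $V(G)\setminus(B\cup T\cup Q\cup Q')$. As $E$ avoids $Q'$, Lemma \ref{escape} gives $|X_0|\le|Q|/2+o(|X_0|)$, contrary to \eqref{cut}. Hence $m(X_0)>\lambda^2$.

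For the sets $A\cap V$ and $N(A)\cap V$, choose gaps $j_i$ with $iJ<j_i<(i+1)J$ for $i=1,2,3$. For $i=1,2$, put
\[
\Omega_i=Y_{j_{i+1}}\setminus Y_{j_i+1},\qquad t_i=m(X_0\cap T_i\cap\Omega_i),\qquad q_i=m(Q\cap\Omega_i).
\]
Then $t_1+t_2\ge m(X_0)-4\vartheta$ and $q_1+q_2<m(X_0)$. Consequently some $i$ has $t_i\ge10\iota$ and $q_i<t_i+\mu_2$. Let $(F,S)$ be the cell given by \eqref{local} for $\Omega_i$. The set $\Omega_i$ avoids $Q'$ and contains mass at most $2\vartheta$ of $T_{3-i}$. Therefore
\[
m(S)\le q_i+m(T_i\cap S)+4\iota\le m(T_i\cap(F\cup S))+\mu_2+5\iota\le\tfrac12+2\mu_2.
\]
By \eqref{cell}, this gives $m(T_i\cap(F\cup S))\ge\frac12-5\mu_2$ and $m(F)\ge\frac12-3\mu_2$. The cell avoids $Y_{J+1}$, so it is slim. By the maximality of $\mathcal F_i$, some $(F',S')\in\mathcal F_i$ has $|F\cap F'|\ge d^{3/2}$.

By Lemma \ref{count}, the sets $F\cup S$ and $F'\cup S'$ share mass at least $1-5\iota$. So their union $Z$ has mass at most $1+5\mu_1$, and $m(T_i\cap(F'\cup S'))\ge0.49$. By \eqref{half}, $m(T_i\cap F')\ge0.21$. Thus $F'$ contains matched terminals of mass $0.002$, and none of them lies in $F\subseteq A$. It follows that $(F\cup F',\,Z\setminus(F\cup F'))$ is an $\iota$-cell whose second set has mass at most
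\[
1+5\mu_1-\bigl(\tfrac12-3\mu_2\bigr)-0.002<0.499.
\]
This contradicts \eqref{cell} and completes the proof.
\end{proof}

\end{document}
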